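\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Inn{\operatorname{Inn}}
\newcommand\End{\operatorname{End}}
\newcommand\Epi{\operatorname{Epi}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\GL{\operatorname{GL}}
\newcommand\tr{\operatorname{tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\ab{\mathrm{ab}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\cN{\mathcal{N}}

\title[Subgroups of small index in $\Aut(F_n)$]{The congruence subgroup property for automorphism groups of free groups up to index $2^{n^2/1000}$}
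\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be a free group of sufficiently large rank $n$. We prove that every subgroup of $\Aut(F_n)$ or $\Out(F_n)$ of index at most $2^{n^2/1000}$ is a congruence subgroup. More generally, every unitary representation of $\Aut(F_n)$ of dimension at most $2^{n^2/1000}$ has finite image, and each of its irreducible summands occurs in an explicit monomial representation attached to a finite quotient of $F_n$. The proof reconstructs this quotient from the representation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The familiar finite-dimensional modules over the automorphism group $\Aut(F_n)$ of a free group all come from quotients of $F_n$. The spaces $A_d(n)$ of Jacobi diagrams, whose module structure was studied by Katada \cite{Katada}, come from nilpotent quotients: her theorem on the Andreadakis filtration implies that the action on $A_d(n)$ factors through the automorphism group of the free nilpotent group of class $2d-1$. The arithmetic representations of Grunewald and Lubotzky \cite{GL} come from virtually abelian quotients. The permutation representations of Gilman \cite{Gilman}, which map $\Aut(F_n)$ onto large alternating or symmetric groups, come from finite quotients.

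The basic question behind these constructions is whether there are any other modules. For modules with finite image, this is the \emph{congruence subgroup problem} for $\Aut(F_n)$. Asada \cite{Asada} solved it affirmatively for $n=2$; see also \cite{BER,BL}. To our knowledge it is open for every $n\geq3$.

The classification results that we know of for $n\geq 3$ concern very small representations. Potapchik and Rapinchuk \cite{PR} and Kielak \cite{Kielak} treat representations of $\Aut(F_n)$ and $\Out(F_n)$ whose dimension is linear and quadratic in $n$, respectively. The closest work is that of Baumeister, Kielak and Pierro \cite{BKP}. They find the smallest non-abelian quotient of $\Aut(F_n)$, and give an exponential lower bound for the degree of a nontrivial action of its subgroup of index $2$. A bound of that kind must stop at $2^n-1$, where the first examples occur. Other rigidity results concern the image of the inner automorphisms \cite{LL,AG} and the dynamics on representation spaces in large rank \cite{CDM}.

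In this paper we answer the question for all unitary representations, and hence for all permutation representations, of dimension at most $2^{n^2/1000}$. This range contains the actions on the epimorphisms from $F_n$ onto every finite group of order at most $2^{n/1000}$. Throughout, $n_0$ denotes a sufficiently large absolute constant.

\subsection{Congruence subgroups}
Write $F=F_n$ and $\Gamma=\Aut(F)$. For a normal subgroup $N$ of finite index in $F$, put
$$\Gamma[N]=\{\alpha\in\Gamma\mid \alpha(g)N=gN\text{ for all }g\in F\}.$$
A subgroup of $\Gamma$ is a \emph{congruence subgroup} if it contains some $\Gamma[N]$. One may take $N$ characteristic, and then $\Gamma[N]$ is the kernel of $\Gamma\to\Aut(F/N)$. A subgroup of $\Out(F)$ is a congruence subgroup if it contains the kernel of $\Out(F)\to\Out(F/N)$ for such a characteristic $N$.

\begin{theorem}[see Theorem \ref{csp}]\label{introcsp}
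For $n\geq n_0$, every subgroup of $\Aut(F_n)$ or $\Out(F_n)$ of index at most $2^{n^2/1000}$ is a congruence subgroup.
\end{theorem}

\subsection{Unitary representations of $\Aut(F_n)$}
Let $Q=F/N$. The determinant of the Fox Jacobian is a homomorphism $\delta_N\colon\Gamma[N]\to\Z[Q^{\ab}]^{\times}$, whose kernel we denote by $\Gamma^1[N]$. When $n\geq4\log_2|Q|+4$, we give explicit generators of $\Gamma[N]$ and $\Gamma^1[N]$, and we find that the image of $\delta_N$ is $\pm Q^{\ab}$ (Theorem \ref{gen} and Corollary \ref{det}). A character $\omega$ of $\pm Q^{\ab}$ then gives a representation
$$W(N,\omega)=\Ind_{\Gamma[N]}^{\Gamma}(\omega\circ\delta_N)$$
of dimension at most $|Q|^n$. For trivial $\omega$, it is the permutation representation on the orbit of the epimorphism $F\to Q$.

\begin{theorem}[see Theorem \ref{unitary}]
Let $n\geq n_0$, and let $W$ be an irreducible unitary representation of $\Aut(F_n)$ of dimension $d\leq2^{n^2/1000}$. Then $W$ is a summand of some $W(N,\omega)$ with $[F_n:N]\leq4d^{7/n}$. In particular, $W$ has finite image.
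\end{theorem}

We deduce this from a criterion that holds in every dimension. Let $x_1,\dots,x_n$ be a basis of $F$. For a nonzero finite-dimensional unitary representation $W$, let $\theta(W)$ be the dimension of the subspace fixed by all the transvections $x_n\mapsto x_nx_i$ $(i<n)$, divided by $\dim W$.

\begin{theorem}[see Theorem \ref{criterion}]
Let $n\geq n_0$. If $\theta(W)\geq2^{-n/150}$, then $W$ has a nonzero vector fixed by $\Gamma^1[N]$ for some $N$ with $[F_n:N]\leq2/\theta(W)$.
\end{theorem}

We do not solve the congruence subgroup problem for arbitrary index; see Remark \ref{limit}. Nor do we classify non-unitary modules such as $A_d(n)$.

\subsection{Recovering a quotient of $F_n$ from a representation}
Take two disjoint parts $A$ and $B$ of a basis, and multiply the letters of $B$ by words in $A$. This gives commuting copies of the free group $F_A$ in $\Gamma$. A random irreducible constituent of $W$ under their product determines a random quotient of $F_A$. We show that this quotient is small with appreciable probability. When it is small, it does not depend on $A$ and $B$, up to an exponentially small error. These quotients of free factors are then glued into a quotient of $F$, and property (T) removes the error.

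Several ideas come from elsewhere. Measuring a representation by its restriction to a block of transvections follows the theory of rank for finite classical groups \cite{GH}; compare also \cite{GLT}. The averaging over subsets in Section \ref{s4} is a form of the method of random subproducts \cite{BLS}. The estimates for families of projections are standard in quantum information theory \cite{JNVWY}, and our use of property (T) is in the spirit of \cite{Ioana}. Section \ref{s3} is modelled on stability for $K_1$ and the Whitehead lemma \cite{Bass}. The only deep result we use is the theorem of Kaluba, Kielak and Nowak \cite{KKN}.

\subsection{Organization of the paper}
Section \ref{s2} fixes notation and collects the tools. Section \ref{s3} gives generators of $\Gamma[N]$ and $\Gamma^1[N]$. Section \ref{s4} attaches random quotients of free factors to a unitary representation, and Section \ref{s5} glues them. The main theorems are proved in Section \ref{s6}.

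\section{Preliminaries}\label{s2}

Fix a basis $X$ of $F$, and write $F_A=\langle A\rangle$ for $A\subset X$. Let $\Gamma^+<\Gamma$ consist of the automorphisms with determinant $1$ on $F^{\ab}$. When we describe an automorphism, the basis elements or free factors that are not mentioned are fixed. All constants implied by $O(\cdot)$ are absolute.

\subsection{Transvections}
For $b\in X$ and $u\in F_{X\setminus\{b\}}$, let $r_b(u)\in\Gamma^+$ be the automorphism $b\mapsto bu$. The map $r_b$ is a homomorphism. If $\alpha\in\Gamma$ fixes $b$ and preserves $F_{X\setminus\{b\}}$, then
\begin{equation}\label{conj}
\alpha\,r_b(u)\,\alpha^{-1}=r_b(\alpha(u)).
\end{equation}
Let $A,B\subset X$ be disjoint. The groups $r_b(F_A)$, $b\in B$, commute with one another, so they define a homomorphism $(F_A)^B\to\Gamma$. Let $b\in J\subset B$, and let $\sigma$ send $j$ to $jb^{-1}$ for all $j\in J\setminus\{b\}$. Evaluation on $X$ gives
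\begin{equation}\label{diag}
\sigma\,r_b(u)\,\sigma^{-1}=\prod_{j\in J}r_j(u)\qquad(u\in F_A).
\end{equation}
Moreover, $\sigma$ commutes with $r_{b'}(F_A)$ for $b'\in B\setminus J$.

\begin{lemma}\label{schreier}
Let $A'\subset A\subset X$, and let $M\lhd F_A$ satisfy $F_{A'}M=F_A$. Then $M$ is generated by the subgroups $M\cap F_{A'\cup\{x\}}$, $x\in A$.
\end{lemma}
\begin{proof}
Take Schreier generators for a transversal contained in $F_{A'}$.
\end{proof}

\subsection{Property (T)}
The \emph{Nielsen transvections} are the automorphisms $x\mapsto xy^{\pm1}$ and $x\mapsto y^{\pm1}x$ for distinct $x,y\in X$. The Kazhdan constant of $\Gamma^+$ with respect to them is at least a constant multiple of $n^{-1/2}$. We use this in the following form.

\begin{theorem}[Kaluba--Kielak--Nowak \cite{KKN}]\label{T}
There is a constant $C$ with the following property. For $n\geq6$ and any vector $\xi$ in a unitary representation of $\Gamma^+$, there is a $\Gamma^+$-invariant vector $\xi_0$ such that
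$$\|\xi-\xi_0\|\leq C\sqrt n\,\max_s\|s\xi-\xi\|,$$
where $s$ runs over the Nielsen transvections.
\end{theorem}

\subsection{Measurements}
Let $W\neq0$ be a finite-dimensional Hilbert space. We normalize the trace on $\End(W)$ by $\tr(1)=1$, and put $\|T\|^2=\tr(T^*T)$.

A \emph{measurement} is a finite family $P=(P(a))_a$ of orthogonal projections with sum $1$. Its indices are called \emph{outcomes}. For two measurements with the same outcomes, put
$$\|P-P'\|^2=\sum_a\|P(a)-P'(a)\|^2=2\sum_{a\neq a'}\tr\bigl(P(a)P'(a')\bigr).$$
The \emph{product} of measurements $P_1,\dots,P_t$ is the $\End(W)$-valued function
$$\Xi(a_1,\dots,a_t)=P_1(a_1)\cdots P_t(a_t).$$
We give such functions the $\ell^2$-norm.

\begin{lemma}\label{meas}
\begin{enumerate}
\item The numbers $\|\Xi(a_1,\dots,a_t)\|^2$ form a probability distribution. Its marginal on the first $j$ outcomes is $\|P_1(a_1)\cdots P_j(a_j)\|^2$.
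\item Replacing $P_i$ by $P_i'$ changes $\Xi$ by a vector of norm $\|P_i-P_i'\|$.
\item For $T\in\End(W)$ and orthogonal projections $R_1,\dots,R_t$, we have
$$\|T-TR_1\cdots R_t\|^2\leq t\,\bigl(\|T\|^2-\|TR_1\cdots R_t\|^2\bigr).$$
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sum_a\|P(a)T\|^2=\sum_a\|TP(a)\|^2=\|T\|^2$. Summing over outcomes from the outside inwards gives (1) and (2). For (3), use $\|T-TR\|^2=\|T\|^2-\|TR\|^2$ at each of the $t$ steps, and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Generators of $\Gamma[N]$}\label{s3}

Throughout this section, $N\lhd F$ has finite index, $Q=F/N$ and $\ell=\lfloor\log_2|Q|\rfloor$. Every generating family of $Q$ has a generating subfamily with at most $\ell$ members.

\subsection{Frames}
A \emph{frame} is a pair $(L,c)$ with $F=L*\langle c\rangle$ and $1\neq c\in N$. Given a frame and a basis $Y$ of $L$, let $G(L,c)\leq\Gamma[N]$ be generated by the following automorphisms:
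\begin{itemize}
\item[(a)] $c\mapsto cu$ and $c\mapsto uc$, for $u\in N\cap L$;
\item[(b)] $y\mapsto yc$ and $y\mapsto cy$, for $y\in Y$;
\item[(c)] $c\mapsto gc^{\pm1}g^{-1}$, for $g\in L$.
\end{itemize}
The next lemma is implicit in the work of Day and Putman \cite{DP}.

\begin{lemma}
The group $G(L,c)$ does not depend on $Y$.
\end{lemma}
\begin{proof}
Inverting an element of $Y$ does not change the group. By Nielsen's theorem, it remains to replace $x\in Y$ by $x'=xz$, where $z\in Y\setminus\{x\}$, and to show that the new generators lie in the old group. Four generators need to be checked. In the old basis they read as follows:
\begin{align*}
(x'\mapsto cx')&=(x\mapsto cx), & (z\mapsto cz)&=(x\mapsto xc^{-1},\ z\mapsto cz),\\
(x'\mapsto x'c)&=(x\mapsto xzcz^{-1}), & (z\mapsto zc)&=(x\mapsto xzc^{-1}z^{-1},\ z\mapsto zc).
\end{align*}
The automorphism $x\mapsto xzcz^{-1}$ is conjugate to $x\mapsto xc$ by a generator of type (c). The other three are products of it, generators of type (b), and their inverses.
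\end{proof}

\begin{lemma}\label{trans}
Let $n\geq2\ell+3$. Then frames exist, the group $G=G(L,c)$ is the same for all of them, and $G$ acts transitively on them.
\end{lemma}
\begin{proof}
For a frame $f$ and $\alpha\in\Gamma[N]$, we have $G(\alpha f)=\alpha G(f)\alpha^{-1}$. Hence the condition $f'\in G(f)f$ is an equivalence relation, and equivalent frames have the same group. We show that there is exactly one class.

Call an element $y$ of a basis $Z$ of $F$ \emph{redundant} if $Z\setminus\{y\}$ generates $Q$. Such elements exist, since $n>\ell$. For a redundant $y$, the pair $(\langle Z\setminus\{y\}\rangle,yw)$ is a frame for a suitable $w\in\langle Z\setminus\{y\}\rangle$. By (a), its class $[Z,y]$ does not depend on $w$. Every frame arises in this way.

Suppose that $L'=\langle Z\setminus\{y,y'\}\rangle$ maps onto $Q$, where $y\neq y'$. Choose $w,w'\in L'$ such that $c=yw$ and $c'=y'w'$ lie in $N$. The frames $(L'*\langle c'\rangle,c)$ and $(L'*\langle c\rangle,c')$ are exchanged by the transposition of $c$ and $c'$. The group of the first frame contains the transvections between $c$ and $c'$ and the inversion of $c$, so it contains this transposition. Thus $[Z,y]=[Z,y']$.

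For arbitrary redundant $y$ and $y'$, choose subsets $S\subset Z\setminus\{y\}$ and $S'\subset Z\setminus\{y'\}$ that generate $Q$ and have size at most $\ell$. There is $y''\in Z$ outside $S\cup S'\cup\{y,y'\}$, and then $[Z,y]=[Z,y'']=[Z,y']$. So the class depends only on $Z$.

Finally, an elementary Nielsen move involves at most two elements of $Z$. Since $n\geq\ell+3$, some redundant element is not involved. It gives the same frame before and after the move.
\end{proof}

We will often use the following observation.
\begin{equation}\label{star}
\parbox{0.86\textwidth}{If $F=L*\langle y\rangle$, $LN=F$ and $u\in N\cap L$, then $y\mapsto yu$ is the generator $c\mapsto cu$ for a frame $(L,c)$.}
\end{equation}
Indeed, one takes $c=wy\in N$ with $w\in L$.

\begin{theorem}\label{gen}
If $n\geq4\ell+4$, then $\Gamma[N]=G$.
\end{theorem}
\begin{proof}
By Lemma \ref{trans}, each element of $\Gamma[N]$ is the product of an element of $G$ and an element of $\Gamma[N]$ that fixes $c$ and preserves $L$. Repeat this inside $L$, and continue as long as the rank is at least $2\ell+3$. The generators used at each stage are generators of $G$ for some frame of $F$. We arrive at a decomposition $F=D*C$, where $C\subset N$ and $D$ has rank $m=2\ell+2$. It remains to prove that $\sigma\in G$ whenever $\sigma\in\Gamma[N]$ preserves $D$ and is the identity on $C$.

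Let $x_1,\dots,x_m$ and $c_1,\dots,c_{n-m}$ be bases of $D$ and $C$, and note that $n-m\geq m$. Put $e_i=c_ix_i$ for $i\leq m$ and $e_i=c_i$ for $i>m$. Then $F=D*C'$, where $C'=\langle e_1,\dots,e_{n-m}\rangle$. Let $\sigma'$ be equal to $\sigma$ on $D$ and to the identity on $C'$. The automorphism $\sigma'^{-1}\sigma$ fixes $D$ and multiplies each $e_i$ on the right by an element of $N\cap D$. It lies in $G$ by \eqref{star}. So it suffices to show that $\sigma'\in G$.

Define $\iota\colon D\to C'$ by $\iota(x_i)=e_i$, and put $\hat z=z\,\iota(z)^{-1}\in N$ for $z\in D$. If $(z_i)$ is a basis of $D$, then the $\hat z_i$ and the $e_j$ form a basis of $F$. We have
$$\widehat{z_iz_j}=\hat z_i\cdot\iota(z_i)\,\hat z_j\,\iota(z_i)^{-1},\qquad
\widehat{z_i^{-1}}=\iota(z_i)^{-1}\,\hat z_i^{-1}\,\iota(z_i).$$
Thus an elementary Nielsen move on $(z_i)$ changes $(\hat z_i)$ by a generator of type (a) or (c) that fixes $C'$. Consequently, some $\gamma\in G$ fixes $C'$ and sends $\hat x_i$ to $\widehat{\sigma(x_i)}$ for all $i$. Now $\gamma^{-1}\sigma'$ fixes $C'$ and sends $\hat x_i$ to $\hat x_i\,\iota(\sigma(x_i)x_i^{-1})$. The last factor lies in $N\cap C'$, so $\gamma^{-1}\sigma'\in G$.
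\end{proof}

\subsection{The subgroup $\Gamma^1[N]$}
Let $I_F$ be the augmentation ideal of $\Z F$. The group $\Gamma[N]$ acts linearly on the free $\Z[Q^{\ab}]$-module $\Z[Q^{\ab}]\otimes_{\Z F}I_F$ of rank $n$. We define $\delta_N$ to be the determinant of this action, and $\Gamma^1[N]=\ker\delta_N$. The map $\partial g=1\otimes(g-1)$ sends bases of $F$ to bases of this module. It satisfies $\partial(gh)=\partial g+\bar g\,\partial h$, where $\bar g$ is the image of $g$ in $Q^{\ab}$.

\begin{corollary}\label{det}
Let $n\geq4\ell+4$, and fix a frame $(L,c)$ and a basis $Y$ of $L$.
\begin{enumerate}
\item The image of $\delta_N$ is $\pm Q^{\ab}$.
\item The group $\Gamma^1[N]$ is generated by the automorphisms {\rm(a)} and the conjugates of the automorphisms {\rm(b)} by the automorphisms {\rm(c)}.
\item We have $\Gamma^1[N]\supset\Gamma[N']$, where $N'=[N,N]N^3$.
\end{enumerate}
\end{corollary}
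\begin{proof}
The generators (a) and (b) act by unitriangular matrices, while $c\mapsto gc^{\pm1}g^{-1}$ has determinant $\pm\bar g$. This proves (1).

Let $E\leq\Gamma^1[N]$ be the group described in (2). The automorphisms (c) form a group $T$ that normalizes $E$. By Theorem \ref{gen}, $E$ is normal in $\Gamma[N]=ET$. Write $L=L'*\langle c'\rangle$ with $c'\in N$, and let $T'\leq T$ be given by the condition $g\in L'$. Since $c\mapsto ucu^{-1}$ lies in $E$ for $u\in N\cap L$, the group $T'$ maps onto $\Gamma[N]/E$, and this map factors through $Q\times\Z/2$. The conjugate of $T'$ by the transposition of $c$ and $c'$ also maps onto $\Gamma[N]/E$, and it commutes with $T'$. Hence $\Gamma[N]/E$ is abelian, of order at most $2|Q^{\ab}|$. Together with (1), this gives (2).

The restriction of $\partial$ to $N$ is a homomorphism, so $\partial$ vanishes modulo $3$ on $N'$. Therefore $\delta_N(\alpha)\equiv1\pmod3$ for $\alpha\in\Gamma[N']$. By (1), this forces $\delta_N(\alpha)=1$.
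\end{proof}

\begin{corollary}\label{few}
Let $n\geq4\ell+4$. Let $X_1,X_2\subset X$ be disjoint nonempty subsets, each of which generates $Q$, and let $b\in X\setminus(X_1\cup X_2)$. Put
$$\Lambda=r_b(N\cap F_{X_1\cup X_2}).$$
Then $\Gamma^1[N]$ is generated by at most $4n^2|Q|$ conjugates of $\Lambda$ by elements of $\Gamma[N]\cap\Gamma^+$.
\end{corollary}
\begin{proof}
For $x\in X\setminus X_1$, choose $w_x\in F_{X_1}$ with $c_x=w_xx\in N$. These elements and $X_1$ form a basis. For $x\in X_2$, the inversion of $c_x$ normalizes $\Lambda$ and lies in $\Gamma[N]\setminus\Gamma^+$. So we may use conjugates by arbitrary elements of $\Gamma[N]$. All of them lie in $\Gamma^1[N]$.

Let $Y=X\setminus\{b\}$, $L=F_Y$ and $\Lambda'=r_b(N\cap L)$. By permuting the $c_x$ with $x\neq b$, we see that each group $r_b(N\cap F_{X_1\cup\{x\}})$, $x\in Y$, lies in a conjugate of $\Lambda$. By Lemma \ref{schreier}, $\Lambda'$ lies in a group generated by at most $n$ conjugates of $\Lambda$.

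Now $\Lambda'$ is the group of all $c\mapsto cu$ for the frame $(L,c)$ with $c=c_b$. By Lemma \ref{trans}, the corresponding group for any other frame is conjugate to $\Lambda'$. The generators (a) for $(L,c)$ lie in two such conjugates, those of the frames $(L,c^{\pm1})$. Each of the $2(n-1)$ generators (b) lies in one such conjugate by \eqref{star}, because $Y\setminus\{y\}$ contains $X_1$ or $X_2$. In Corollary \ref{det}(2), it suffices to let $g$ run through representatives of $Q$, which leaves $2|Q|$ automorphisms of type (c). In total, we need at most $2+4(n-1)|Q|\leq4n|Q|$ conjugates of $\Lambda'$.
\end{proof}

\section{Random quotients of free factors}\label{s4}

From now on, $n\geq3$ and $W\neq0$ is a finite-dimensional unitary representation of $\Gamma$. We write elements of $\Gamma$ for the operators by which they act. Let $\theta_i$ be the normalized trace of the projection onto the subspace fixed by $r_b(F_A)$, where $|A|=i$ and $b\notin A$. It does not depend on the choice of $A$ and $b$. Put $\theta=\theta_{n-1}=\theta(W)$.

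\subsection{Changing the free factor}

\begin{lemma}\label{theta}
For $0\leq i\leq n-1$, we have $0\leq\theta_i-\theta\leq3\cdot2^{-i}$.
\end{lemma}
\begin{proof}
Write $X\setminus\{b\}=\{x_1,\dots,x_{n-1}\}$ and $z=r_b(x_{n-1})$. For $i\leq n-2$, let $p_i$ be the projection onto the subspace fixed by $r_b(\langle x_1,\dots,x_i\rangle)$, and put $p=p_{n-2}$.

By \eqref{conj}, we have $\tr(r_b(w)z)=\tr z$ for all $w\in\langle x_1,\dots,x_{n-2}\rangle$. Each $p_i$ lies in the closed convex hull of these operators $r_b(w)$. Hence $\tr((p_i-p)z)=0$.

Let $f$ be the projection onto the subspace fixed by $z$. Since $(z+z^*)/2\geq2f-1$, we obtain $\tr((p_i-p)f)\leq\frac12\tr(p_i-p)$. Therefore
$$\theta_{i+1}\leq\tr(p_if)\leq\tfrac12(\theta_i-\theta_{n-2})+\theta_{n-2},$$
and so $\theta_i-\theta_{n-2}\leq2^{-i}$ by induction.

Finally, $\theta_i-\theta_{i+1}$ is the rank of $(z-1)p_i$ divided by $\dim W$, which does not increase with $i$. Thus $\theta_{n-2}-\theta\leq\theta_{n-3}-\theta_{n-2}\leq2^{3-n}$, and the lemma follows.
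\end{proof}

\subsection{The random subgroup $N_{A,B}$}
Let $A,B\subset X$ be disjoint and nonempty, and identify $B$ with $\{1,\dots,m\}$. The isotypic components of $W$ under $(F_A)^B$ are indexed by tuples $\tau=(\tau_1,\dots,\tau_m)$ of classes of irreducible unitary representations of $F_A$. Choose a component at random, with probability proportional to its dimension. The distribution of $\tau$ is invariant under permutations of $B$. Define
$$N_{A,B}=\ker\tau_1\cap\dots\cap\ker\tau_m\ \lhd\ F_A.$$

Let $K$ be the closure of the image of $F_A$ in $\mathrm U(W)^m$ under $(r_1,\dots,r_m)$, and let $\mu$ be its Haar probability measure. Each $\tau_j$ is an irreducible representation of $K$. Let $K_\tau$ be the common kernel of the $\tau_j$ in $K$. Then
$$\mu(K_\tau)=[F_A:N_{A,B}]^{-1},$$
where the right-hand side is $0$ if the index is infinite.

Let $\chi_j\colon K\to\C$ be the character of $\tau_j$, normalized by $\chi_j(1)=1$. For $J\subset B$, put
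$$\Phi_J=\prod_{j\in J}\frac{1+\chi_j}{2}.$$

\begin{lemma}\label{self}
Let $0\leq i<m$, let $h$ be a function of $\tau_1,\dots,\tau_i$, and let $J\subset\{i+1,\dots,m\}$. For all $u\in K$, we have
$$\E\bigl[h\,(1-\Phi_J(u))\bigr]=(1-2^{-|J|})\,\E\bigl[h\,(1-\chi_{i+1}(u))\bigr].$$
\end{lemma}
\begin{proof}
By continuity, we may assume that $u$ comes from $F_A$. Regard $h$ as an operator that is scalar on each isotypic component for the first $i$ copies of $F_A$. For a nonempty subset $J'\subset J$, we have
$$\E\Bigl[h\prod_{j\in J'}\chi_j(u)\Bigr]=\tr\Bigl(h\prod_{j\in J'}r_j(u)\Bigr)=\tr\bigl(h\,r_{i+1}(u)\bigr)=\E[h\,\chi_{i+1}(u)].$$
The middle equality follows from \eqref{diag} and a permutation of $\{i+1,\dots,m\}$, since the conjugating elements commute with the first $i$ copies of $F_A$, and hence with $h$. Now average over all subsets $J'\subset J$, including the empty one.
\end{proof}

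The function $\Phi_B$ equals $1$ on $K_\tau$. The main estimate of this section says that it is negligible elsewhere.

\begin{lemma}\label{gap}
We have $\displaystyle\E\int_{K\setminus K_\tau}|\Phi_B|^2\,d\mu\leq144\,m\,(3/4)^m$.
\end{lemma}
\begin{proof}
Define nonnegative functions on $K$ by
$$f_j=1-\re\chi_j,\qquad s=\sum_{j=1}^mf_j,\qquad g_i=\prod_{j\leq i}(1-f_j/2),\qquad g=g_m.$$
Since $|(1+\chi_j)/2|^2\leq1-f_j/2$, we have $|\Phi_B|^2\leq g$.

We first fix $u\in K$, and put $a_i=\E[g_i(u)]$. Apply Lemma \ref{self} with $h=g_i(u)$ and $J=\{i+1,\dots,m\}$. With all functions evaluated at $u$, we obtain
$$2(a_i-a_{i+1})=\E[g_if_{i+1}]\geq\E[g_i(1-\re\Phi_J)]\geq\tfrac12\E[g_i(1-|\Phi_J|^2)]\geq\tfrac12(a_i-a_m).$$
It follows that $a_i-a_m\leq(3/4)^i$. By symmetry,
\begin{equation}\label{gs}
\E[g(u)s(u)]\leq m\,\E[g_{m-1}(u)f_m(u)]=2m(a_{m-1}-a_m)\leq3m(3/4)^m.
\end{equation}

We now fix $\tau$ instead, and put $\eta=\int_Kgs\,d\mu$. In view of \eqref{gs}, it suffices to prove that
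\begin{equation}\label{48}
\int_{K\setminus K_\tau}g\,d\mu\leq48\eta.
\end{equation}
We have $f_j(u)=\frac12\|\tau_j(u)-1\|^2$ in the normalized Hilbert--Schmidt norm. Hence $\lambda=\sqrt s$ is continuous, subadditive, and invariant under inversion and conjugation. Let $V=\{\lambda\leq1/4\}$. Since $g\geq1-s/2$, we have
$$\int_{K\setminus V}g\,d\mu\leq16\eta,\qquad\mu\{1/4<\lambda\leq1\}\leq32\eta.$$
If $\mu(V)\leq32\eta$, then \eqref{48} follows at once.

Suppose that $\mu(V)>32\eta$. Then no $u$ satisfies $1/2<\lambda(u)\leq3/4$, because $uV$ would be contained in $\{1/4<\lambda\leq1\}$. By induction on word length, $\lambda\leq1/2$ on the subgroup $H$ generated by $V$. This subgroup is open and normal in $K$. On it we have $\re\chi_j\geq3/4$, so $\tau_j$ has a nonzero $H$-fixed vector. As $\tau_j$ is irreducible, $H$ acts trivially on it. Thus $V\subset K_\tau$, and \eqref{48} holds in this case too.
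\end{proof}

\begin{proposition}\label{index}
If $|A|,|B|\geq k$, then $\E\,[F_A:N_{A,B}]^{-1}=\theta+O(0.9^k)$.
\end{proposition}
\begin{proof}
We have $\E\int_K\chi_1\,d\mu=\theta_{|A|}$. Lemma \ref{self} with $i=0$ and Lemma \ref{theta} give
$$\E\int_K\Phi_B\,d\mu=\theta+O(2^{-k}).$$
The contribution of $K_\tau$ to the left-hand side is $\E\,[F_A:N_{A,B}]^{-1}$. By Lemma \ref{gap} and the Cauchy--Schwarz inequality, the remainder has absolute value at most $12\sqrt m\,(3/4)^{m/2}=O(0.9^m)$.
\end{proof}

\subsection{A lower bound for $\theta$}
The next proposition is the only place where the dimension of $W$ enters.

\begin{proposition}\label{dim}
Let $d=\dim W$ and $k=\lfloor n/3\rfloor$. Then $\theta\geq d^{-2/k}-O(0.9^k)$.
\end{proposition}
\begin{proof}
Take $|A|=k$, $B=\{1,\dots,2k\}$ and $J=\{k+1,\dots,2k\}$. For $1\leq i\leq k$, let $\pi_i$ be the conditional distribution of $\tau_i$ given $\tau_1,\dots,\tau_{i-1}$. Let $\psi_i$ be the corresponding conditional expectation of $\chi_i$.

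By Lemma \ref{self}, $\psi_i$ differs from the conditional expectation of $\Phi_J$ by at most $2^{1-k}$ at every point of $K$. Jensen's inequality, followed by Lemma \ref{gap} and Proposition \ref{index} for the pair $(A,J)$, gives
$$\E\int_K|\psi_i|^2d\mu\leq\E\int_K|\Phi_J|^2d\mu+O(2^{-k})=\theta+O(0.9^k).$$

On the other hand, the orthogonality of characters gives
$$\E\int_K|\psi_i|^2d\mu=\E\sum_{\rho}\frac{\pi_i(\rho)^2}{(\dim\rho)^2}=\E\,\frac{\pi_i(\tau_i)}{(\dim\tau_i)^2}.$$
For a tuple that occurs, put $e=\prod_{i\leq k}\dim\tau_i\leq d$. The probability $\prod_{i\leq k}\pi_i(\tau_i)$ of $(\tau_1,\dots,\tau_k)$ is at least $e/d$. By the inequality of arithmetic and geometric means,
$$\frac1k\sum_{i=1}^k\frac{\pi_i(\tau_i)}{(\dim\tau_i)^2}\geq(de)^{-1/k}\geq d^{-2/k}.$$
Taking expectations finishes the proof.
\end{proof}

\section{Gluing the quotients}\label{s5}

In this section we assume that $\theta\geq2^{-n/150}$, and we put
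$$q=2/\theta,\qquad k=\lfloor n/7\rfloor,\qquad\varepsilon=(q\cdot0.9^k)^{1/2}.$$
Since $q^3\leq8\cdot2^{n/50}$ and $0.9^{1/7}<2^{-1/50}$, we have
\begin{equation}\label{small}
n^3q^2\varepsilon^2\longrightarrow0\qquad(n\to\infty),
\end{equation}
uniformly in $W$.

\subsection{Compatibility}
Let $A,B\subset X$ be disjoint, with $|A|,|B|\geq k$. We define a measurement $P_{A,B}$ whose outcomes are the normal subgroups $M\lhd F_A$ of index at most $q$, together with a symbol $\infty$. The operator $P_{A,B}(M)$ projects onto the sum of the isotypic components with $N_{A,B}=M$. The operator $P_{A,B}(\infty)$ projects onto the sum of those with $[F_A:N_{A,B}]>q$.

Let $A'\subset A$. Outcomes $M$ for $A$ and $M'$ for $A'$ are \emph{compatible} if both are $\infty$, or if both are subgroups and
$$M'=M\cap F_{A'},\qquad F_{A'}M=F_A.$$

\begin{lemma}\label{compat}
Let $A'\subset A$ and $B'\subset B$, with $|A'|,|B'|\geq k$. Then $P_{A,B}$ and $P_{A',B'}$ commute, and
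$$\sum_{M,M'\text{ incompatible}}\tr\bigl(P_{A,B}(M)P_{A',B'}(M')\bigr)=O(\varepsilon^2).$$
\end{lemma}
\begin{proof}
The isotypic projections for $(F_A)^B$ commute with those for its subgroup $(F_{A'})^{B'}$. Their joint eigenspaces, weighted by dimension, give a joint distribution of $M=N_{A,B}$ and $M'=N_{A',B'}$. Let $i$ and $i'$ be the indices of these two subgroups.

We always have $M\cap F_{A'}\subset M'$, so $F_{A'}/M'$ is a quotient of a subgroup of $F_A/M$. If $i'>q$, then both outcomes are $\infty$. If $i=i'\leq q$, then the outcomes are compatible subgroups. In the remaining case we have $i'\leq q$ and $i\geq2i'$, so that $1/i'-1/i\geq1/(2q)$.

By Proposition \ref{index}, the nonnegative variable $1/i'-1/i$ has expectation $O(0.9^k)$. Markov's inequality gives the result.
\end{proof}

Partition $X$ into blocks $X_1,\dots,X_7$ of size at least $k$. For a nonempty proper subset $I\subset\{1,\dots,7\}$, write $X_I=\bigcup_{i\in I}X_i$ and $F_I=F_{X_I}$. Let $P_I=P_{X_I,X_j}$ for some $j\notin I$; we call $X_j$ the \emph{auxiliary block}.

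Let $\Xi$ be the product, in some order, of the $63$ measurements $P_I$ with $1\leq|I|\leq3$. It is a function of a family of outcomes $(M_I)_I$. Such a family is \emph{consistent} if $M_I$ and $M_{I'}$ are compatible whenever $I'\subset I$.

\begin{lemma}\label{order}
Changing the order of the factors or the auxiliary blocks changes $\Xi$ by $O(\varepsilon)$. For every choice, the inconsistent families have probability $O(\varepsilon^2)$ in the distribution of Lemma \ref{meas}(1).
\end{lemma}
\begin{proof}
By Lemma \ref{compat}, both $P_{X_I,X_j}$ and $P_{X_I,X_{j'}}$ are within $O(\varepsilon)$ of $P_{X_I,X_j\cup X_{j'}}$. So Lemma \ref{meas}(2) allows us to change the auxiliary blocks.

Consider adjacent factors $P_I$ and $P_{I'}$. Since $|I\cup I'|\leq6$, we may give $P_I$, $P_{I'}$ and $P_{I\cup I'}$ the same auxiliary block. Group the outcomes of $P_{I\cup I'}$ by the map $M\mapsto M\cap F_I$, $\infty\mapsto\infty$. By Lemma \ref{compat}, the resulting measurement is within $O(\varepsilon)$ of $P_I$. The same holds for $I'$, and the two grouped measurements commute. Hence exchanging the two factors changes $\Xi$ by $O(\varepsilon)$. This proves the first assertion.

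Let $I'\subsetneq I$, and put $P_I$ and $P_{I'}$ first, with the same auxiliary block. By Lemmas \ref{meas}(1) and \ref{compat}, the restriction of $\Xi$ to the families with $M_I$ and $M_{I'}$ incompatible then has norm $O(\varepsilon)$. By the first assertion, this remains true for every other choice. There are boundedly many pairs $I'\subsetneq I$, so the second assertion follows.
\end{proof}

Let $\cN$ be the finite set of normal subgroups of $F$ of index at most $q$. Let $\cN^*$ consist of those $N\in\cN$ for which every block generates $F/N$.

\begin{lemma}\label{glue}
In a consistent family, either all outcomes are $\infty$ or none is. The map $N\mapsto(N\cap F_I)_I$ is a bijection from $\cN^*$ onto the set of consistent families of subgroups.
\end{lemma}
\begin{proof}
The first assertion holds because any two of the sets $I$ are joined by a chain of inclusions. The map takes values in consistent families, and it is injective by Lemma \ref{schreier}.

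Let $(M_I)$ be a consistent family of subgroups, and put $Q=F_{\{1\}}/M_{\{1\}}$. If $1\in I$, then the inclusion of $F_{\{1\}}$ in $F_I$ identifies $Q$ with $F_I/M_I$. The resulting maps $F_I\to Q$ are compatible with restriction. They are therefore the restrictions of a single homomorphism $F\to Q$. Let $N$ be its kernel.

We have $M_I=N\cap F_I$ whenever $1\in I$. By restriction from $I\cup\{1\}$, the same holds whenever $|I|\leq2$. All the $M_I$ have the same index, so $N\in\cN^*$. For the remaining triples $I$, the equality $M_I=N\cap F_I$ follows from Lemma \ref{schreier}.
\end{proof}

\subsection{An almost invariant vector}
The group $\Gamma$ acts unitarily on $\ell^2(\cN,\End(W))$ by
$$(\alpha\xi)(N)=\alpha\,\xi(\alpha^{-1}(N))\,\alpha^{-1}.$$
Choose $\Xi$ so that its first factor is $P_{\{1,2\}}$, with auxiliary block $X_3$. Define
$$\xi(N)=\Xi\bigl((N\cap F_I)_I\bigr)\quad(N\in\cN^*),\qquad\xi(N)=0\quad(N\notin\cN^*).$$

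\begin{proposition}\label{almost}
For $n\geq n_0$, we have $\|\xi\|^2\geq1/(2q)$. Moreover, $\|s\xi-\xi\|=O(\varepsilon)$ for every Nielsen transvection $s$.
\end{proposition}
\begin{proof}
By Proposition \ref{index}, the first outcome differs from $\infty$ with probability at least
$$\theta-1/q-O(0.9^k)=1/q-O(0.9^k).$$
Lemmas \ref{order} and \ref{glue} give $\|\xi\|^2\geq1/q-O(\varepsilon^2)$. The first assertion now follows from \eqref{small}.

Choose two blocks $X_i$ and $X_{i'}$ whose union contains the two letters involved in $s$, and choose a third block $X_o$. Put $I_0=\{o,i,i'\}$. Let $\mathcal C$ be the list consisting of $I_0$ and the four sets $\{o,l\}$ with $l\notin I_0$. For each $I\in\mathcal C$, take an auxiliary block with index outside $I\cup I_0$. Define
$$\zeta(N)=\prod_{I\in\mathcal C}P_I(N\cap F_I)\quad\text{if }F_{\{o\}}N=F,$$
and $\zeta(N)=0$ for the other $N\in\cN$.

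The automorphism $s$ preserves $F_{I_0}$, and $sP_{I_0}(M)s^{-1}=P_{I_0}(s(M))$ by \eqref{conj}. For the other $I\in\mathcal C$, it fixes $F_I$ pointwise and commutes with $P_I$. Hence $s\zeta=\zeta$. It remains to show that $\|\xi-\zeta\|=O(\varepsilon)$.

Let $\Xi'$ be a product of the $63$ measurements that begins with the list $\mathcal C$, with the auxiliary blocks just chosen. Define $\xi'$ from $\Xi'$ in the same way as $\xi$ from $\Xi$. By Lemma \ref{order}, $\|\xi-\xi'\|=O(\varepsilon)$. Each $\xi'(N)$ is either $0$ or the product of $\zeta(N)$ with at most $63$ projections on the right. So Lemma \ref{meas}(3) gives
$$\|\zeta-\xi'\|^2\leq63\,(\|\zeta\|^2-\|\xi'\|^2).$$

By Lemma \ref{schreier}, a subgroup $N$ with $F_{\{o\}}N=F$ is determined by $(N\cap F_I)_{I\in\mathcal C}$. Thus $\|\zeta\|^2$ is at most the probability, for $\Xi'$, that the first outcome is not $\infty$. By Lemma \ref{glue}, $\|\xi'\|^2$ is the probability that this happens and that the family is consistent. The difference is $O(\varepsilon^2)$ by Lemma \ref{order}.
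\end{proof}

\section{Unitary representations and subgroups of small index}\label{s6}

\subsection{Vectors fixed by $\Gamma^1[N]$}

\begin{theorem}\label{criterion}
Let $n\geq n_0$, and let $W$ be a finite-dimensional unitary representation of $\Gamma$ with $\theta(W)\geq2^{-n/150}$. Then $W$ has a nonzero vector fixed by $\Gamma^1[N]$ for some $N\lhd F$ with $[F:N]\leq2/\theta(W)$.
\end{theorem}
\begin{proof}
We keep the notation of Section \ref{s5}. By Proposition \ref{almost} and Theorem \ref{T}, there is a $\Gamma^+$-invariant vector $\xi_0$ with $\|\xi-\xi_0\|^2=O(n\varepsilon^2)$.

Fix $b\in X_3$. For $N\in\cN^*$, put $\Lambda_N=r_b(N\cap F_{\{1,2\}})$. Let $e_N$ be the projection onto the orthogonal complement of the subspace fixed by $\Lambda_N$. By our choice of the first factor of $\Xi$, we have $e_N\xi(N)=0$. Therefore
$$\sum_{N\in\cN^*}\|e_N\xi_0(N)\|^2\leq\|\xi-\xi_0\|^2=O(n\varepsilon^2).$$
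On the other hand, Proposition \ref{almost} and \eqref{small} give
$$\sum_{N\in\cN^*}\|\xi_0(N)\|^2\geq(\|\xi\|-\|\xi-\xi_0\|)^2\geq\frac1{4q}.$$
So there is $N\in\cN^*$ such that $T=\xi_0(N)$ is nonzero and
$$\|e_NT\|^2/\|T\|^2=O(nq\varepsilon^2).$$

The group $H=\Gamma[N]\cap\Gamma^+$ preserves $N$, so it commutes with $T$. Hence each eigenspace $U$ of $TT^*$ is $H$-invariant. Since $\Lambda_N\leq H$, the ratio $\|e_NT\|^2/\|T\|^2=\tr(e_NTT^*)/\tr(TT^*)$ is a weighted average of the numbers $1-\dim U^{\Lambda_N}/\dim U$. So for some eigenspace $U\neq0$, the subspace $U^{\Lambda_N}$ has codimension $O(nq\varepsilon^2)\dim U$ in $U$. The same is true for every $H$-conjugate of $\Lambda_N$.

We have $4\log_2q+4\leq n$, so Corollary \ref{few} applies. It shows that $\Gamma^1[N]$ is generated by at most $4n^2q$ of these conjugates. Thus the subspace of $U$ fixed by $\Gamma^1[N]$ has codimension $O(n^3q^2\varepsilon^2)\dim U$. By \eqref{small}, this subspace is nonzero.
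\end{proof}

\subsection{Unitary representations}

\begin{theorem}\label{unitary}
Let $n\geq n_0$, and let $W$ be an irreducible unitary representation of $\Gamma$ of dimension $d\leq2^{n^2/1000}$. Then there is $N\lhd F$ with $[F:N]\leq4d^{7/n}$ such that the following hold.
\begin{enumerate}
\item The representation $W$ is a summand of $W(N,\omega)$ for some character $\omega$.
\item If $M$ is a characteristic subgroup of finite index in $F$ with $M\subset[N,N]N^3$, then $\Gamma[M]$ acts trivially on $W$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $k'=\lfloor n/3\rfloor$. For large $n$, we have $2/k'\leq7/n$ and $d^{-2/k'}\geq2^{-n/160}$. The error term in Proposition \ref{dim} is much smaller than $2^{-n/160}$. Hence
$$\theta(W)\geq\tfrac12\,d^{-2/k'}\geq2^{-n/150}.$$
Theorem \ref{criterion} provides $N$ of index at most $4d^{7/n}$ with $W^{\Gamma^1[N]}\neq0$.

By Corollary \ref{det}(1), $\Gamma[N]$ acts on this subspace through the finite abelian group $\pm(F/N)^{\ab}$. So it acts on some line by a character $\omega\circ\delta_N$, and (1) follows from Frobenius reciprocity.

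By Corollary \ref{det}(3), the group $\Gamma[M]$ in (2) fixes a nonzero vector. It is normal in $\Gamma$ and $W$ is irreducible, so it fixes all of $W$.
\end{proof}

\begin{corollary}
For each $C>1$, the number of classes of irreducible unitary representations of $\Aut(F_n)$ of dimension at most $C^n$ stays bounded as $n\to\infty$.
\end{corollary}
\begin{proof}
For large $n$, Theorem \ref{unitary} applies, and only quotients $Q$ of order at most $4C^7$ occur. For a finite group $H$ with $n>\log_2|H|$, the group $\Gamma$ is transitive on the set $\Epi(F,H)$ of epimorphisms \cite[Section 3]{Lubotzky}. So there are boundedly many relevant representations $W(N,\omega)$ up to isomorphism.

By Mackey's formula, the endomorphism algebra of $W(N,\omega)$ has dimension at most the number of $\Gamma$-orbits on $\Epi(F,Q)^2\subset\Hom(F,Q\times Q)$. For large $n$, this is at most the number of subgroups of $Q\times Q$.
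\end{proof}

\subsection{Subgroups of $\Aut(F_n)$ and $\Out(F_n)$}
We can now prove Theorem \ref{introcsp}, with an explicit level.

\begin{theorem}\label{csp}
Let $n\geq n_0$ and $1\leq m\leq2^{n^2/1000}$. Let $R$ be the intersection of all normal subgroups of $F_n$ of index at most $4m^{7/n}$, and put $M=[R,R]R^3$.
\begin{enumerate}
\item Every unitary representation of $\Aut(F_n)$ of dimension at most $m$ is trivial on the kernel of $\Aut(F_n)\to\Aut(F_n/M)$.
\item Every subgroup of $\Aut(F_n)$ of index at most $m$ contains this kernel.
\item Every subgroup of $\Out(F_n)$ of index at most $m$ contains the kernel of $\Out(F_n)\to\Out(F_n/M)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The subgroup $M$ is characteristic and has finite index. Part (1) follows by applying Theorem \ref{unitary}(2) to each irreducible summand. For a subgroup $H\leq\Gamma$ of index at most $m$, applying (1) to $\ell^2(\Gamma/H)$ gives (2). Finally, the preimage in $\Gamma$ of the kernel in (3) is $\Inn(F)\,\Gamma[M]$. So (3) follows by applying (2) to the preimage of the given subgroup.
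\end{proof}

\begin{remark}\label{limit}
We have not optimized the constant $1/1000$. The exponent $n^2$, however, is where a new phenomenon appears. For $F/N\cong\Z/3$, the group $\Gamma[N]$ maps onto a subgroup of finite index in $\GL_{n-1}(\Z[e^{2\pi i/3}])$ \cite{GL}. By Bass, Milnor and Serre \cite{BMS}, this linear group has non-congruence subgroups of index $2^{O(n^2)}$, defined by power residue symbols. Their preimages have index $2^{O(n^2)}$ in $\Aut(F_n)$. We do not know whether these preimages are congruence subgroups.
\end{remark}

\end{document}
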